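\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Fourier coefficients of cusp forms on ${\rm O}(2,5)$ and ${\rm SU}(2,2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Orthogonal modular forms, Hermitian modular forms, Fourier coefficients, Kloosterman sums, theta series}
\subjclass[2020]{11F30, 11F50, 11F55}

\begin{abstract}
We determine the optimal exponent in the bound for the Fourier coefficients of holomorphic cusp forms attached to a maximal lattice of signature $(2,5)$. For Hermitian cusp forms of degree two we save $5/12$ over Hecke's exponent, where no saving beyond $1/2$ is possible.
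\end{abstract}
\maketitle

\section{Introduction}

\subsection{Statement of results}
Let $(M,Q)$ be an isotropic maximal even lattice of signature $(1,n-1)$, and let $L=U\oplus M$, where $U$ is a hyperbolic plane. For $n=5$, every maximal even lattice of signature $(2,n)$ has this shape. Let $F$ be a holomorphic cusp form of integral weight $k\geq 3$ for the discriminant kernel $\widetilde{\rm SO}{}^+(L)$. If $\mathcal{C}$ is one of the two cones on which $Q>0$, then
\[
F(Z)=\sum_{v\in M^{\#}\cap\,\mathcal{C}}a(v)e((v,Z)),\qquad Z\in M\otimes\R+i\mathcal{C}.
\]
We say that a \emph{saving} $\delta$ is admissible if $a(v)\ll Q(v)^{k/2-\delta+\eps}$ for all such $F$. Two facts are classical:
\begin{itemize}
\item the value $\delta=0$ is admissible, by Hecke's argument;
\item no $\delta>1/2$ is admissible, because of the lifts of Jacobi forms (see Section \ref{lifts}).
\end{itemize}
The analogue of the Ramanujan problem for the full space of cusp forms is to find the largest admissible saving.

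The case $n=3$ contains the Siegel cusp forms of degree two, where the question goes back to Resnikoff and Salda\~na \cite{RS}. For ${\rm Sp}_4(\Z)$, Kitaoka \cite{Ki} obtained $\delta=1/4$, Kohnen \cite{Ko} obtained $13/36$, and recently Wang and Yi \cite{WY} reached $5/12$; see also \cite{As} for matrices with small minimum. Kohnen's method, which is also the starting point of \cite{As,WY}, bounds $a(v)$ in terms of the Petersson norm of a Fourier--Jacobi coefficient $\phi_m$. It extends to $n=4,5$ by the work of B\"ocherer and Kohnen \cite{BK} on Jacobi forms of matrix index, and gives $\delta=1/4$ when combined with the trivial bound $\|\phi_m\|^2\ll m^k$. In the Hermitian case the Dirichlet series formed with these norms was studied in \cite{RSe}. To reach $\delta=1/2$ along these lines one needs the Ramanujan-type bound $\|\phi_m\|^2\ll m^{k-1+\eps}$.

We solve the problem for $n=5$ without proving that bound.

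\begin{theorem}\label{thm1}
Let $n=5$. Then
\[
a(v)\ll_{F,\eps}Q(v)^{(k-1)/2+\eps}
\]
for all $v\in M^{\#}\cap\mathcal{C}$. For every sufficiently large even $k$ there is a cusp form for which the exponent $(k-1)/2$ cannot be lowered.
\end{theorem}

There is no condition on the content or the shape of $v$. For $n=4$ we fall short of the optimal exponent in general. Let $\mathcal{I}$ be the set of primitive isotropic vectors of $M$ on the boundary of $\mathcal{C}$. By reduction theory,
\begin{equation}\label{min}
\min(v):=\min_{\ell\in\mathcal{I}}\,(v,\ell)\ll Q(v)^{1/2}.
\end{equation}

\begin{theorem}\label{thm2}
Let $n=4$. Then
\[
a(v)\ll_{F,\eps}\min(v)^{2/3}Q(v)^{k/2-3/4+\eps}\ll Q(v)^{k/2-5/12+\eps}.
\]
In particular, the saving $1/2$ holds in the range $\min(v)\leq Q(v)^{3/8}$.
\end{theorem}

Let $\mathcal{O}$ be the ring of integers of an imaginary quadratic field. The Hermitian $2\times2$ matrices over $\mathcal{O}$, with $Q=\det$, form a maximal lattice $M$ of signature $(1,3)$, and $\widetilde{\rm SO}{}^+(L)$ corresponds to ${\rm SU}(2,2;\mathcal{O})$ by \cite{KRW}. This gives the following consequence.

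\begin{cor}
The Fourier coefficients of a Hermitian cusp form of degree two and weight $k\geq3$ for ${\rm SU}(2,2;\mathcal{O})$ satisfy $a(T)\ll(\det T)^{k/2-5/12+\eps}$.
\end{cor}

\subsection{Sketch of the proof}
Suppose that $m=\min(v)\asymp Q(v)^{1/2}$. The Jacobi form $\phi_m$ is controlled by its coefficients $a(v')$ with $Q(v')\ll m$, and for these much smaller indices we have a sharp mean square bound. However, a given class $v'$ occurs in $\phi_m$ with multiplicity about
\[
R(v',m)=\#\{\ell\in\mathcal{I}:(v',\ell)=m\},
\]
a representation number of a definite form in $n-1$ variables with large determinant. Our pointwise bound for $R(v',m)$ exceeds its average by the factor $m^{1/(n-1)}$. This leads to Theorem \ref{thm2}. The multiplicity is genuinely larger for imprimitive $v'$, and we prove by an induction on scales that these carry little mass.

For $n=5$ we write $\phi_m$ as a Poincar\'e series and split it into a regular and an exceptional term, according to whether or not $R(v',m)$ is of the expected size. The regular term has the norm predicted by the Ramanujan-type bound. We do not estimate the norm of the exceptional term. Instead we express its contribution to $a(v)$ in terms of Kloosterman sums. The Rallis inner product formula bounds the variance of $R(v',m)$ over a genus, so exceptional classes are rare. This rarity and square-root cancellation in the Kloosterman sums are together exactly enough.

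\subsection{Further results and remarks}
Along the way we estimate the Petersson norms.

\begin{theorem}\label{thm3}
For $n\in\{4,5\}$ we have $\|\phi_m\|^2\ll_{F,\eps}m^{k-1+1/(n-1)+\eps}$.
\end{theorem}

Any improvement of this exponent for $n=4$ would improve Theorem \ref{thm2}. The treatment of the exceptional term does not help there, because the average multiplicity is bounded and the exceptional classes are no longer rare enough.

\section{Notation and preliminaries}

\subsection{General notation}
We write $e(z)=\exp(2\pi iz)$, $\tau=x+i\eta\in\mathbb{H}$ and $d\sigma=\eta^{-2}dx\,d\eta$. Bilinear forms are normalized by $(v,v)=2Q(v)$, and $\#$ in the exponent denotes the dual lattice. Throughout, $n\in\{4,5\}$, $\nu=n-2$, and $N$ is the level of $M$, so that $NQ(v)\in\Z$ on $M^{\#}$. The content $f(v)$ is the largest $f\in\mathbb{N}$ with $v\in fM^{\#}$. A sum over $[v]$ runs over the classes of $M^{\#}\cap\mathcal{C}$ modulo $\Gamma_M=\widetilde{\rm SO}{}^+(M)$, under which $a(v)$ is invariant.

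Implied constants may depend on $M$, $F$ and $\eps$, and the value of $\eps$ is not the same at each occurrence. Sums over $X$ are dyadic. For a rational number $y$ we write $(y,c)$ for the greatest common divisor of $c$ and the numerator of $y$.

\subsection{The Weil representation}
Let $(\Lambda,q_\Lambda)$ be a positive definite even lattice of rank $s$ with bilinear form $\langle\cdot,\cdot\rangle$. Put $\D=\Lambda^{\#}/\Lambda$, let $\D[c]$ be its $c$-torsion, and let $(\delta_\mu)$ be the standard basis of $\C[\D]$. Under $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(\Z)$ the theta series $\sum_{w\in\Lambda^{\#}}e(q_\Lambda(w)\tau)\delta_w$ is multiplied by $(c\tau+d)^{s/2}\varrho(\gamma)$, where $\varrho$ is the unitary Weil representation. For $c>0$ we have \cite[Proposition 1.6]{Sh}
\begin{equation}\label{shintani}
\varrho(\gamma)_{\mu',\mu}=\frac{e(-s/8)}{(c^s|\D|)^{1/2}}\sum_{\lambda\in\Lambda/c\Lambda}e\Big(\frac{aq_\Lambda(\mu'+\lambda)-\langle\mu'+\lambda,\mu\rangle+dq_\Lambda(\mu)}{c}\Big).
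\end{equation}
For $\kappa\in s/2+\Z$ the formula $(G|\gamma)(\tau)=e^{-i\kappa\arg(c\tau+d)}\bar\varrho(\gamma)^{-1}G(\gamma\tau)$ defines an action of $\SL_2(\Z)$ on functions $G:\mathbb{H}\to\C[\D]$. Let $\mathcal{H}(\Lambda,\kappa)$ be the space of invariant measurable functions with $\|G\|^2=\int_{\SL_2(\Z)\backslash\mathbb{H}}|G|^2d\sigma<\infty$. For $0\neq y\in-q_\Lambda(\mu)+\Z$ put
\[
\A_{y,\mu}(G)=\int_{\Omega_y}G_\mu(\tau)e(-yx)\,d\sigma,\qquad\Omega_y=\{0\leq x\leq1,\ 1\leq|y|\eta\leq2\}.
\]

Let $\Gamma_\infty$ be generated by $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, and for $\Gamma_\infty$-invariant $u$ let $P[u]=\sum_{\gamma\in\Gamma_\infty\backslash\SL_2(\Z)}u|\gamma$. Suppose that $u=w(\eta)e(y'x)\delta_{\mu'}$, where $y'\in-q_\Lambda(\mu')+\Z$ and $w$ vanishes near $0$. By the usual unfolding, the terms with $c\neq0$ contribute to $\A_{y,\mu}(P[u])$ at most
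\begin{equation}\label{unfold}
\sum_{\pm}\sum_{c\geq1}|K^{\pm}(c)|\int_{1/|y|}^{2/|y|}\int_{\R}\Big|w\Big(\frac{\eta}{c^2|\tau|^2}\Big)\Big|\frac{dx\,d\eta}{\eta^2},
\end{equation}
where $K^{\pm}(c)=\sum^{*}_{d\bmod c}\varrho(\gamma)_{\mu',\pm\mu}\,e((ay'+dy)/c)$.

\subsection{Exponential sums}
Choose representatives $\mu,\mu'\in\Lambda^{\#}$ and define the integers $t=y+q_\Lambda(\mu)$ and $t'=y'+q_\Lambda(\mu')$. By \eqref{shintani} we have $|K^\pm(c)|=(c^s|\D|)^{-1/2}|H(c)|$ with
\[
H(c)=\sideset{}{^*}\sum_{a\bmod c}\ \sum_{\lambda\in\Lambda/c\Lambda}e\Big(\frac{a(q_\Lambda(\lambda)+\langle\mu',\lambda\rangle+t')\mp\langle\mu,\lambda\rangle+\bar at}{c}\Big).
\]
For $s=1$ such sums are estimated in \cite{Ko} and \cite[Lemma 1]{BD} by means of Gauss sums and $p$-adic stationary phase. We use the same two tools.

\begin{lemma}\label{exp}
Write $c=c_1c_2$ with $c_1\mid(2|\D|)^\infty$ and $(c_2,2|\D|)=1$.

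{\rm(a)} We have $K^\pm(c)\ll c^{\eps}(|\D[c_1]|/|\D|)^{1/2}c_1c_2^{1/2}(y',c_2)^{1/2}$.

{\rm(b)} Let $(L_0,q)$ be a fixed lattice of rank $3$ and level $N$, and let $\Lambda=(L_0,mq)$. Then
\[
K^\pm(c)\ll c^{\eps}m^{-3/2}c_1^{3/2}c_2^{1/2}(Nmy',c^2)^{1/2}.
\]
\end{lemma}

\begin{proof}
We may take the upper sign. By the Chinese remainder theorem $H(c)$ factors into sums of the same shape whose numerators are multiplied by units. These units play no role below.

Modulo $c_2$ we complete the square in $\lambda$. This gives a factor of modulus $c_2^{s/2}$ times a Kloosterman or Sali\'e sum with phase $ay'+\bar ay$, which is $\ll c_2^{1/2+\eps}(y',c_2)^{1/2}$. For any modulus $c$, squaring out shows that
\begin{equation}\label{gauss}
\Big|\sum_{\lambda\in\Lambda/c\Lambda}e\Big(\frac{aq_\Lambda(\lambda)+\langle\xi,\lambda\rangle}{c}\Big)\Big|\leq c^{s/2}|\D[c]|^{1/2},\qquad(a,c)=1,\ \xi\in\Lambda^{\#}.
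\end{equation}
Applying this modulo $c_1$ proves (a).

For (b) write $\mu=r/m$ and $\mu'=r'/m$ with $r,r'\in L_0^{\#}$. The numerator in $H(c)$ becomes
\[
a(mq(\lambda)+(r',\lambda)+t')-(r,\lambda)+\bar at,
\]
and $my'=mt'-q(r')$. It suffices to show for $c=p^\alpha$ that
\begin{equation}\label{local}
H(c)\ll c^3(Nmy',c^2)^{1/2}.
\end{equation}
If $p$ divides all of $c,m,r,r',t,t'$, we cancel it. This divides the left hand side by at most $p^4$ and the right hand side by $p^4$. So we assume that there is no such common factor. Put $h=(c,m)$, and let $g$ be the largest divisor of $h$ with $r,r'\in gL_0^{\#}$. Since $(m,g^2)$ divides both $Nmy'$ and $c^2$, it is enough to prove $H(c)\ll c^3(m,g^2)^{1/2}$.

The $\lambda$-sum is $O((ch)^{3/2})$ by \eqref{gauss}. Shifting $\lambda$ by $(c/h)L_0$ shows that it vanishes unless $ar'-r\in hL_0^{\#}$, and this determines $a$ modulo $h/g$. Hence $H(c)\ll c^{5/2}h^{1/2}g$, which suffices if $g^2\mid m$. If $g^2\nmid m$, then $(m,g^2)\geq h$, and we only need
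\begin{equation}\label{goal}
H(c)\ll c^3h^{1/2}.
\end{equation}
This follows from the previous bound when $g^2\leq c$.

Now let $g^2>c$. Then $p\mid g$, so $p\nmid(t,t')$. If $h=c$, we fix $\lambda$ and apply Weil's bound to the $a$-sum, obtaining $H(c)\ll c^{7/2}$. If $h<c$, then $\alpha\geq2$ and $c'=p^{\lfloor\alpha/2\rfloor}$ divides $g$. Replace $a$ by $a(1+zc/c')$ and average over $z$ modulo $c'$. Only the $a$ with $a^2t'\equiv t\pmod{c'}$ survive, and there are $O(c/c')=O((pc)^{1/2})$ of them. Thus $H(c)\ll p^{1/2}c^2h^{3/2}\leq c^3h^{1/2}$. In both cases \eqref{goal} holds.
\end{proof}

\subsection{Bounds on horocycles}
The first of the next two lemmas is a form of the Poincar\'e series argument of \cite{Ko,BK}.

\begin{lemma}\label{pet}
Let $\beta=\max_{c\geq1}(|\D[c]|/(c|\D|))^{1/2}$. For $G\in\mathcal{H}(\Lambda,\kappa)$ we have
\[
|\A_{y,\mu}(G)|^2\ll(|\D|(1+|y|))^{\eps}\,|y|\,(1+\beta|y|^{1/2})\,\|G\|^2.
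\]
\end{lemma}

\begin{proof}
Let $u=\mathbf{1}_{1\leq|y|\eta\leq2}\,e(yx)\delta_\mu$. Then $\langle G,P[u]\rangle=2\A_{y,\mu}(G)$, so we must bound $\|P[u]\|^2=2\A_{y,\mu}(P[u])$. The terms $c=0$ give $O(|y|)$. The integral in \eqref{unfold} is supported in $c^2|\tau|^2\leq2$, so it is $O(|y|/c)$ and vanishes for $c>2|y|$. Now insert Lemma \ref{exp}(a), sum over $c_2\leq2|y|/c_1$, and note that there are $O((|\D|(1+|y|))^\eps)$ values of $c_1$.
\end{proof}

The second lemma rests on the familiar uncertainty principle for a finite Heisenberg group.

\begin{lemma}\label{sieve}
Let $\Lambda=(L_0,mq)$ with $L_0$ fixed of rank $\nu\geq2$. Let $f\mid m$ and $f_1=f^2/(m,f^2)$. Let $\Pi$ be the projection onto the span of the $\delta_{r/m}$ with $r$ in a given coset of $fL_0^{\#}$. Then for $y>0$ and $G\in\mathcal{H}(\Lambda,\kappa)$ we have
\[
\int_{\Omega_y}|\Pi G|^2d\sigma\ll(1+yf_1^{-1+\eps})\|G\|^2.
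\]
\end{lemma}

\begin{proof}
The range of $\Pi$ is a joint eigenspace of the operators $E_z\delta_{r/m}=e((r,z)/f)\delta_{r/m}$, $z\in L_0/fL_0$. Hence $\Pi_\gamma=\bar\varrho(\gamma)^{-1}\Pi\bar\varrho(\gamma)$ is an average of unimodular multiples of the operators $E'_z=\bar\varrho(\gamma)^{-1}E_z\bar\varrho(\gamma)$. The Weil representation normalizes the Heisenberg group of $\D$, and $E'_z$ is a diagonal operator composed with the translation by $\pm cz/f$. So the commutator of $E'_z$ and $E_{z'}$ is the scalar $e(\pm mc(z,z')/f^2)$. It follows that $\Pi E_z'\Pi=0$ unless $mcz/f^2\in L_0^{\#}$. Counting such $z$ gives
\begin{equation}\label{overlap}
\|\Pi\,\Pi_\gamma\|=\|\Pi\,\Pi_\gamma\Pi\|^{1/2}\ll((c,f_1)/f_1)^{\nu/2}\leq(c,f_1)/f_1.
\end{equation}

Let $\mathcal{B}_\tau$ be the set of $\gamma\in\Gamma_\infty\backslash\SL_2(\Z)$ with $1\leq y\Im\gamma\tau\leq2$. Folding $\Omega_y$ into a fundamental domain, we bound the integral by $\|G\|^2$ times the supremum over $\tau$ of
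\[
\Big\|\sum_{\gamma\in\mathcal{B}_\tau}\Pi_\gamma\Big\|\leq\max_{\gamma\in\mathcal{B}_\tau}\sum_{\gamma'\in\mathcal{B}_\tau}\|\Pi\,\Pi_{\gamma'\gamma^{-1}}\|,
\]
the inequality being Schur's test. The bottom row $(c,d)$ of $\gamma'\gamma^{-1}$ satisfies $|c\gamma\tau+d|^2\leq2$. Thus $|c|\leq2y$, and each $c$ allows $O(1)$ values of $d$. Summing \eqref{overlap} over $c$ finishes the proof.
\end{proof}

\subsection{The Fourier--Jacobi expansion}
Since $M$ is maximal, each $\ell\in\mathcal{I}$ is a basis vector of $U$ in a decomposition $M=U\oplus(L_0,-q)$, where $L_0$ is positive definite of rank $\nu$. We let $\ell$ run through representatives of the finite set $\Gamma_M\backslash\mathcal{I}$ and suppress it from the notation. Write $v\in M^{\#}$ as $(m,r,t)$ with $m=(v,\ell)$, $r\in L_0^{\#}$, $t\in\Z$ and $Q(v)=mt-q(r)$.

The series $\phi_m=\sum_{r,t}a(m,r,t)e(t\tau+(r,z))$ is a Jacobi cusp form of weight $k$ whose index is the lattice $\Lambda=(L_0,mq)$; see \cite{Gr}. Its coefficients depend only on $Q(v)$ and on $r$ modulo $mL_0$. Let $\mathcal{P}_m$ be a set of representatives for these data. They label the orbits of a subgroup of bounded index in the stabilizer of $\ell$ in $\Gamma_M$. Therefore
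\begin{equation}\label{fibre}
\text{each class $[v]$ contains $O(R(v,m))$ elements of $\mathcal{P}_m$.}
\end{equation}

Put $\kappa=k-\nu/2>1$, $b(v)=a(v)Q(v)^{(1-\kappa)/2}$ and $y_v=Q(v)/m$. For $\mathcal{S}\subseteq\mathcal{P}_m$ define
\[
u_{\mathcal{S}}(\tau)=\sum_{v=(m,r,t)\in\mathcal{S}}b(v)\,y_v^{(\kappa-1)/2}\eta^{\kappa/2}e(y_v\tau)\,\delta_{r/m}.
\]
The theta decomposition of $\phi_m$ says that $G_m:=u_{\mathcal{P}_m}$ lies in $\mathcal{H}(\Lambda,\kappa)$. We have
\begin{equation}\label{norms}
\|\phi_m\|^2\asymp m^{k-\nu-1}\|G_m\|^2,\qquad|\A_{y_v,r/m}(G_m)|\asymp y_v^{1/2}|b(v)|.
\end{equation}

Let $\chi\geq0$ be smooth with $\chi(\eta)=0$ for $\eta\leq1/2$ and $\chi(\eta)=1$ for $\eta\geq3/4$. Put $\psi(\tau)=\chi(\eta)/\sum_{\gamma\in\Gamma_\infty\backslash\SL_2(\Z)}\chi(\Im\gamma\tau)$. This function is smooth and equals $1/2$ for $\eta>2$, and $G_m=P[\psi G_m]$. At each point only $O(1)$ terms of $P[\psi u_{\mathcal S}]$ are non-zero, so Parseval's identity gives
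\begin{equation}\label{cusp}
\|P[\psi u_{\mathcal{S}}]\|^2\ll\int_{1/2}^\infty\int_0^1|u_{\mathcal{S}}|^2\frac{dx\,d\eta}{\eta^2}\ll\sum_{v\in\mathcal{S}}|b(v)|^2e^{-y_v}.
\end{equation}

Finally, we need the mean square bound
\begin{equation}\label{RS}
\sum_{[v]:\,Q(v)\leq X}|b(v)|^2\ll X^{n/2}.
\end{equation}
Since $Q(\Im Z)^{k/2}F(Z)$ is bounded, we have $\sum_v|a(v)|^2\exp(-4\pi(v,Y)X^{-1/2})\ll X^k$ for all $Y\in\mathcal{C}$ with $Q(Y)=1$. Integrate over the quotient of this hyperboloid by $\Gamma_M$, which has finite volume, and unfold. Stabilizers have bounded order, so we get $\sum_{[v]:Q(v)\leq X}|a(v)|^2\ll X^k$, and \eqref{RS} follows. In particular, for any $B\geq m$ the terms with $y_v>B^\eps$ contribute $O(1)$ to \eqref{cusp}.

\section{Counting isotropic vectors}

Let $v\in M^{\#}\cap\mathcal{C}$ be primitive and $D=Q(v)$. In this section $\Lambda=(M\cap v^\perp,-Q)$, a positive definite lattice of rank $\nu+1$. The map $(v,\cdot):M\to\Z$ is onto, so $M/\Lambda\cong\Z$. The orthogonal projection of $M^{\#}$ to $v^\perp$ is $\Lambda^{\#}$. Hence the image of $M$ is a cyclic subgroup of bounded index in $\D$, and
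\begin{equation}\label{cyclic}
|\D|=2D|\det M|,\qquad|\D[c]|\ll c.
\end{equation}
The vectors $\ell\in M$ with $(v,\ell)=m$ project to a coset $\mu+\Lambda$, and
\begin{equation}\label{sphere}
R(v,m)\leq\#\{w\in\mu+\Lambda:q_\Lambda(w)=m^2/(4D)\}.
\end{equation}

\subsection{Pointwise bounds}

\begin{lemma}\label{count}
Let $v$ have content $f$, and let $D=Q(v)$ and $T\geq\max(1,D)$. For $m\leq T$ and $g\in\mathbb{N}$ we have
\begin{align}
R(v,m)&\ll f^{1/2}\,T^{\nu-1+\eps}D^{-\nu/2+1/(\nu+1)},\label{c1}\\
\sum_{m\leq T,\ g\mid m}R(v,m)&\ll((f,g)/g)^{1/2}\,T^{\nu+\eps}D^{-\nu/2}.\label{c2}
\end{align}
\end{lemma}

\begin{proof}
We have $R(v,m)=R(v/f,m/f)$, which vanishes unless $f\mid m$. Passing to $v/f$, $T/f$ and $g/(f,g)$, and using $(\nu-1)/(\nu+1)\leq1/2$, we reduce to the case $f=1$.

For \eqref{c1} we slice the sphere into circles, as in \cite{BM}. Take a reduced basis of $\Lambda$ with lengths $1\ll\lambda_1\leq\dots\leq\lambda_{\nu+1}$, whose product is $\asymp D^{1/2}$. The sphere in \eqref{sphere} has radius $O(\rho)$, where $\rho=TD^{-1/2}\geq D^{1/2}$. Once all but the first two coordinates are fixed, we are left with a definite binary quadratic equation with coefficients of size $T^{O(1)}$. It has $O(T^\eps)$ solutions by the divisor bound. Thus
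\[
R(v,m)\ll T^\eps\prod_{i\geq3}(1+\rho/\lambda_i).
\]
The product is $\ll\rho D^{-1/6}$ if $\nu=2$, and $\ll\rho+\rho^2D^{-1/4}\ll\rho^2D^{-1/4}$ if $\nu=3$. This is \eqref{c1}.

For $g\geq D^{2/(\nu+1)}$, \eqref{c2} follows by summing \eqref{c1}. Let $g$ be smaller. Every $\ell$ counted in \eqref{c2} is congruent modulo $gM$ to a zero of $q_\Lambda$ in $\Lambda/g\Lambda$. By \eqref{gauss} and \eqref{cyclic} the number of these zeros is $\ll g^\nu\sum_{c\mid g}c^{1-\nu/2}\ll g^{\nu+\eps}$. Since $\ell$ is primitive, it lies in one of $O(g^{\nu-1+\eps})$ classes modulo $g$ up to multiplication by units.

If $\ell\neq\ell'$ and $\ell'\equiv z\ell\pmod g$ with $(z,g)=1$, then $g^2$ divides $Q(\ell'-z\ell)=-z(\ell,\ell')$, so $(\ell,\ell')\geq g^2$. Write $\ell=\frac12(v,\ell)D^{-1/2}(D^{-1/2}v+\omega)$ with $\omega\in v^\perp\otimes\R$ and $q_\Lambda(\omega)=1$, and similarly for $\ell'$. Then
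\[
g^2\leq(\ell,\ell')=\frac{(v,\ell)(v,\ell')}{4D}\,q_\Lambda(\omega-\omega').
\]
So within one class the points $\omega$ are $\gg g/\rho$ apart on a sphere of dimension $\nu$. The sum in \eqref{c2} is therefore $\ll g^{\eps}(g^{\nu-1}+\rho^\nu/g)$. This suffices, since $g^{\nu-1/2}\leq D^{(2\nu-1)/(\nu+1)}\leq D^{\nu/2}\leq\rho^\nu$ for $\nu=2,3$.
\end{proof}

\subsection{The variance over a genus}
Let $n=5$, so that $\Lambda$ has rank $4$. Let $\mathbf{O}$ be its orthogonal group and $\mathbf{K}\subseteq\mathbf{O}(\mathbb{A}_f)$ the group of isometries of $\hat\Lambda=\Lambda\otimes\hat\Z$ that act trivially on $\D$. Put $\mathcal{X}=\mathbf{O}(\Q)\backslash\mathbf{O}(\mathbb{A}_f)/\mathbf{K}$. By \eqref{cyclic} we have $|{\rm O}(\D)|\ll D^\eps$, and Siegel's mass formula gives
\begin{equation}\label{mass}
|\mathcal{X}|\ll D^{3/2+\eps}.
\end{equation}
For $h\in\mathcal{X}$ let $\Theta_h$ be the $\C[\D]$-valued form of weight $2$ whose $\mu$-component is the theta series of the rational vectors in $h(\mu+\hat\Lambda)$. We write $\mathbb{E}$ for the average over $\mathcal{X}$ with respect to Haar measure. Each point has weight $\asymp1/|\mathcal{X}|$.

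\begin{lemma}\label{rallis}
For every holomorphic cusp form $\Phi$ of weight $2$ and type $\varrho$ we have
\[
\mathbb{E}\,|\langle\Theta_h,\Phi\rangle|^2\ll D^{-1/2+\eps}\langle\Phi,\Phi\rangle,
\]
where the Petersson products are taken over $\SL_2(\Z)\backslash\mathbb{H}$.
\end{lemma}

\begin{proof}
View the components $\Phi_\mu$ as vectors in the space $\pi$ of cusp forms on $\SL_2(\mathbb{A})$ generated by holomorphic forms of weight $2$. By the Ramanujan conjecture for such forms, $\pi$ is tempered at all primes. Let $\omega$ be the adelic Weil representation of $\Lambda\otimes\Q$, with the self-dual measure. Let $\varphi_\mu$ be the Gaussian times the characteristic function of $\mu+\hat\Lambda$. The vector $\xi=\sum_\mu\varphi_\mu\otimes\bar\Phi_\mu$ in $\omega\otimes\bar\pi$ is fixed by $\SL_2(\hat\Z)$, and $\|\xi\|^2\asymp|\D|^{-1/2}\langle\Phi,\Phi\rangle$.

Let $S$ consist of $\infty$ and the primes dividing $2|\D|$, and let $\chi_\Lambda$ be the character of $\Q(\sqrt{|\D|})$. The Rallis inner product formula, which in this anisotropic case rests on the Siegel--Weil formula of \cite{KR} (see also \cite{GQT}), states the following. Forms with different systems of Hecke eigenvalues outside $S$ have orthogonal theta lifts, and an eigenform satisfies
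\[
\mathbb{E}\,|\langle\Theta_h,\Phi\rangle|^2=C\,\frac{L^S(1,{\rm Ad}\,\Phi\otimes\chi_\Lambda)}{L^S(2,\chi_\Lambda)\zeta^S(2)}\int_{\SL_2(\Q_S)}\langle g\xi,\xi\rangle\,dg.
\]
Here $\SL_2(\Z_p)$ has volume one and $C$ is absolute. We may thus assume that $\Phi$ is an eigenform. As $\chi_\Lambda$ is even, the $L$-function in the numerator has no pole, and its value is $O(D^\eps)$ by convexity. The archimedean integral converges to an absolute constant.

For $p\in S$, \eqref{cyclic} and the Jordan decomposition give $\Lambda_p=\Lambda_p'\oplus\Lambda_p''$, where $\Lambda_p'$ has rank at least $3$ and the product $\D'$ of the discriminant groups of the $\Lambda_p'$ has bounded order. Factor $\omega=\omega'\otimes\omega''$ accordingly and write $\xi=\sum_{\mu'\in\D'}\varphi'_{\mu'}\otimes\xi_{\mu'}$ with orthonormal $\varphi'_{\mu'}$. The $\xi_{\mu'}$ span a space of bounded dimension that is stable under $\prod_p\SL_2(\Z_p)$.

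Let $g$ have components ${\rm diag}(p^{\alpha_p},p^{-\alpha_p})$ with $\alpha_p\geq0$. It acts in $\omega'$ by a dilation, so the matrix coefficients of the $\varphi'_{\mu'}$ are $\ll\prod_pp^{-3\alpha_p/2}$. The representation $\omega''\otimes\bar\pi$ is tempered, so by \cite[Theorem 2]{CHH} the matrix coefficients of the $\xi_{\mu'}$ are $\ll\|\xi\|^2\prod_p(1+2\alpha_p)p^{-\alpha_p}$. The double coset of $g$ has volume at most $\prod_p2p^{2\alpha_p}$. Hence the integral is
\[
\ll\|\xi\|^2\prod_{p\in S}\sum_{\alpha\geq0}2(1+2\alpha)p^{-\alpha/2}\ll D^\eps\|\xi\|^2.\qedhere
\]
\end{proof}

\begin{lemma}\label{var}
Let $n=5$, $m\in\mathbb{N}$ and $D\in N^{-1}\mathbb{N}$. There is a number $B\ll(mD)^\eps m^2D^{-3/2}$ such that
\[
\sum_{\substack{[v]\text{ primitive},\ Q(v)=D\\ R(v,m)>B}}R(v,m)^2\ll(mD)^\eps\,m^2\Big(1+\frac mD\Big).
\]
\end{lemma}

\begin{proof}
Call $v$ and $v'$ locally equivalent if they are equivalent under ${\rm O}(M_p)$ for every $p$. For $p\nmid2\det M$, primitive vectors of the same norm are equivalent by Witt's theorem. For the other $p$, Hensel's lemma shows that they are equivalent once they are congruent modulo a fixed power of $p$. So there are $O(1)$ local equivalence classes, and we may restrict to the class of one vector $v$.

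If $v'$ is in this class, choose $g_p\in{\rm O}(M_p)$ with $g_pv=v'$ and a rational isometry $\gamma$ with $\gamma v'=v$. Then $h=(\gamma g_p)_p\in\mathbf{O}(\mathbb{A}_f)$, and $(M,v')$ is isometric to $(hM,v)$. Since $\mathbf{K}$ preserves $M\otimes\hat\Z$, each point of $\mathcal{X}$ arises from $O(1)$ classes $[v']$. Put $y=m^2/(4D)$. By \eqref{sphere}, $R(v',m)$ is at most the coefficient $r_h$ of $e(y\tau)\delta_\mu$ in $\Theta_h$.

By Siegel's formula, $\mathbb{E}\,r_h=4\pi^2y|\D|^{-1/2}\prod_p\beta_p$ with
\[
\beta_p=\sum_{\alpha\geq0}p^{-4\alpha}\sideset{}{^*}\sum_{a\bmod p^\alpha}\ \sum_{\lambda\in\Lambda/p^\alpha\Lambda}e\Big(\frac{a(q_\Lambda(\mu+\lambda)-y)}{p^\alpha}\Big).
\]
From \eqref{gauss} and \eqref{cyclic} we get $\beta_p\ll\sum_\alpha p^{-\alpha/2}\ll1$, while $\beta_p=1+O(p^{-2})$ for $p\nmid2mN|\D|$. So $B=2\,\mathbb{E}\,r_h$ has the stated size.

The difference $\Theta_h-\mathbb{E}\,\Theta_h$ is a cusp form. On cusp forms $\Phi$ of weight $2$, the coefficient of $e(y\tau)\delta_\mu$ is given by the Petersson product with some cusp form $\Phi_0$. Apply Lemma \ref{pet} to $\A_{-y,\mu}(\eta\bar\Phi)$, with $\kappa=-2$ and $\beta\ll D^{-1/2}$. This gives $\langle\Phi_0,\Phi_0\rangle\ll(mD)^\eps y(1+m/D)$. Now \eqref{mass} and Lemma \ref{rallis} yield
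\[
\sum_{h\in\mathcal{X}}(r_h-\mathbb{E}\,r_h)^2\ll|\mathcal{X}|\ \mathbb{E}\,|\langle\Theta_h,\Phi_0\rangle|^2\ll(mD)^\eps Dy\Big(1+\frac mD\Big).
\]
If $r_h>B$, then $r_h\leq2(r_h-\mathbb{E}\,r_h)$, and the lemma follows.
\end{proof}

\section{Imprimitive indices and the Petersson norm}

\subsection{The mass of imprimitive indices}
Let
\[
V(X,f)=\sum_{\substack{[v]:\ X/2<Q(v)\leq X\\ f\mid f(v)}}|b(v)|^2.
\]

\begin{lemma}\label{content}
We have $V(X,f)\ll X^{n/2+\eps}/f$.
\end{lemma}

\begin{proof}
The sum is empty unless $f\ll X^{1/2}$. So by \eqref{RS} the bound
\begin{equation}\label{hyp}
V(X,f)\ll X^{n/2+\theta+\eps}/f
\end{equation}
holds for all $X$ and $f$ with $\theta=1/2$. We show that $\theta$ may be replaced by $\theta/2$. Finitely many iterations then prove the lemma.

Let $g\leq T$. By \eqref{cusp}, \eqref{fibre}, \eqref{c2} with $T^{1+\eps}$ in place of $T$, and \eqref{hyp}, we have
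\begin{equation}\label{mult}
\sum_{m\leq T,\ g\mid m}\|G_m\|^2\ll T+\frac{T^{\nu+\eps}}{g^{1/2}}\sum_{X\ll T^{1+\eps}}X^{-\nu/2}\sum_{f\mid g}f^{1/2}V(X,f)\ll\frac{T^{\nu+1+\theta+\eps}}{g^{1/2}}.
\end{equation}

By \eqref{min}, each class counted in $V(X,f)$ meets $\mathcal{P}_m$ for some $m\ll X^{1/2}$ and one of our finitely many $\ell$. There it satisfies $f\mid m$ and $r\in fL_0^{\#}$. We apply Lemma \ref{sieve} with $y=X/m\gg f$ and write $(m,f^2)=ff_2$, so that $f_1=f/f_2$. By Parseval's identity and \eqref{mult},
\[
V(X,f)\ll X^\eps\sum_{f_2\mid f}\frac{f_2}{f}\sum_{\substack{m\ll X^{1/2}\\ ff_2\mid m}}\frac Xm\|G_m\|^2\ll X^{n/2+\theta/2+\eps}\sum_{f_2\mid f}\frac{f_2^{1/2}}{f^{3/2}}\ll\frac{X^{n/2+\theta/2+\eps}}{f}.\qedhere
\]
\end{proof}

\subsection{Proofs of Theorems \ref{thm3} and \ref{thm2}}
Combining \eqref{cusp}, \eqref{fibre}, \eqref{c1} and Lemma \ref{content}, we obtain
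\[
\|G_m\|^2\ll1+m^{\nu-1+\eps}\sum_{X\ll m^{1+\eps}}X^{-\nu/2+1/(\nu+1)}\sum_{f\mid m}f^{1/2}V(X,f)\ll m^{\nu+1/(\nu+1)+\eps}.
\]
In view of \eqref{norms}, this is Theorem \ref{thm3}.

Let $n=4$, $D=Q(v)$ and $m=\min(v)\ll D^{1/2}$. For $\Lambda=(L_0,mq)$ we have $|\D|\asymp m^2$ and $|\D[c]|\ll(c,m)^2$, so $\beta\ll m^{-1/2}$. Lemma \ref{pet} with $y=D/m$ gives
\[
|b(v)|^2\ll D^\eps(1+D^{1/2}/m)\|G_m\|^2\ll m^{4/3}D^{1/2+\eps}.
\]
Since $a(v)=b(v)D^{k/2-1}$, Theorem \ref{thm2} follows.

\section{The case of signature $(2,5)$}

\subsection{Initial reductions}
Let $n=5$, let $D=Q(v)$ be large, and put $m=\min(v)$ and $y=D/m$. Then $m\ll D^{1/2}\ll y$. We write $A\preccurlyeq B$ for $A\ll D^\eps B$. Since $a(v)=b(v)D^{k/2-5/4}$, our goal is
\begin{equation}\label{final}
b(v)\preccurlyeq D^{3/4}.
\end{equation}
We may assume that $v=(m,r,t)\in\mathcal{P}_m$, and we abbreviate $\A=\A_{y,r/m}$. Call $v'\in\mathcal{P}_m$ \emph{exceptional} if
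\[
Q(v')\leq mD^\eps\qquad\text{and}\qquad R(v',m)>D^\eps f(v')m^2Q(v')^{-3/2},
\]
and \emph{regular} otherwise. Denote the two sets by $\mathcal{E}$ and $\mathcal{R}$. Then $G_m=P[\psi u_{\mathcal{R}}]+P[\psi u_{\mathcal{E}}]$, and by \eqref{norms}
\[
b(v)\ll y^{-1/2}|\A(P[\psi u_{\mathcal{R}}])|+y^{-1/2}|\A(P[\psi u_{\mathcal{E}}])|=:\Sigma_{\mathcal{R}}+\Sigma_{\mathcal{E}}.
\]

\subsection{The regular term}
By \eqref{cusp}, \eqref{fibre} and Lemma \ref{content},
\[
\|P[\psi u_{\mathcal{R}}]\|^2\preccurlyeq1+\sum_{X\preccurlyeq m}\sum_{f\mid m}fm^2X^{-3/2}V(X,f)\preccurlyeq m^3.
\]
The region $\Omega_y$ has area $y/2$. The Cauchy--Schwarz inequality and Lemma \ref{sieve} with $f=m$ therefore give
\begin{equation}\label{reg}
\Sigma_{\mathcal{R}}^2\preccurlyeq(1+y/m)m^3\ll mD\ll D^{3/2}.
\end{equation}

\subsection{The exceptional term}
Expand $\psi(\tau)=\sum_{j\in\Z}\psi_j(\eta)e(jx)$. Here $\psi_j(\eta)\ll(1+|j|)^{-2}$, and $\psi_j$ is supported in $\eta\geq1/2$. Thus $\psi u_{\mathcal{E}}$ is the sum, over $v'=(m,r',t')\in\mathcal{E}$ and $j\in\Z$, of functions $b(v')w(\eta)e(y'x)\delta_{r'/m}$ with $y'=y_{v'}+j$ and
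\[
w(\eta)=\psi_j(\eta)\,\eta^{1/2}(y_{v'}\eta)^{(\kappa-1)/2}e^{-2\pi y_{v'}\eta}\ll(1+|j|)^{-2}\eta^{1/2}\mathbf{1}_{\eta\geq1/2}.
\]
As $y>4$, the terms $c=0$ do not contribute to $\A$. The integral in \eqref{unfold} vanishes unless $c^2\leq2y$, and it is
\[
\ll\frac{1}{(1+|j|)^2}\int_{1/y}^{2/y}\int_{|x|\leq1}\frac{\eta^{1/2}}{c|\tau|}\frac{dx\,d\eta}{\eta^2}\preccurlyeq\frac{y^{1/2}}{c(1+|j|)^2}.
\]
Lemma \ref{exp}(b) and \eqref{fibre} now give
\begin{equation}\label{exc1}
\Sigma_{\mathcal{E}}\preccurlyeq m^{-3/2}\sum_{j\in\Z}\frac1{(1+|j|)^2}\sum_{c\leq\sqrt{2y}}\Big(\frac{c_1}{c_2}\Big)^{1/2}W(c,j),
\end{equation}
where
\[
W(c,j)=\sum_{[v']\text{ exceptional}}|b(v')|\,R(v',m)\,(NQ(v')+Njm,\,c^2)^{1/2}.
\]

An exceptional $v'$ of norm $D'$ and content $f$ has $f\mid m$, and $v'/f$ is counted in Lemma \ref{var} with $(m/f,D'/f^2)$ in place of $(m,D)$. Hence for each $D'\preccurlyeq m$,
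\[
\sum_{\substack{[v']\text{ exceptional}\\ Q(v')=D'}}R(v',m)^2\preccurlyeq\sum_{f\mid m}\frac{m^2}{f^2}\Big(1+\frac{mf}{D'}\Big)\preccurlyeq\frac{m^3}{D'}.
\]
For $X\preccurlyeq m$ we also have $\sum_{D'\leq X}(ND'+Njm,c^2)\preccurlyeq X+c^2\preccurlyeq y$, uniformly in $j$. By the Cauchy--Schwarz inequality and \eqref{RS},
\[
W(c,j)\preccurlyeq\sum_{X\preccurlyeq m}\Big(X^{5/2}\cdot\frac{m^3y}{X}\Big)^{1/2}\preccurlyeq m^{9/4}y^{1/2}.
\]
Summing first over $c_2\leq\sqrt{2y}/c_1$ and then over the $\preccurlyeq1$ values of $c_1$, we find $\sum_{c\leq\sqrt{2y}}(c_1/c_2)^{1/2}\preccurlyeq y^{1/4}$. So \eqref{exc1} becomes
\[
\Sigma_{\mathcal{E}}\preccurlyeq m^{-3/2}\cdot y^{1/4}\cdot m^{9/4}y^{1/2}=(my)^{3/4}=D^{3/4}.
\]
Together with \eqref{reg} this proves \eqref{final}.

\subsection{The lifts}\label{lifts}
It remains to show that the exponent is sharp. The argument applies to $n=4$ as well. For large even $k$ there is a non-zero Jacobi cusp form of weight $k$ and index $L_0$, with coefficients $C(t,r)$ say. Since $L$ is maximal, its Gritsenko lift \cite{Gr} is a cusp form, and it has coefficients
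\[
a(m,r,t)=\sum_{f\mid f(m,r,t)}f^{k-1}C(mt/f^2,r/f).
\]
Choose $v_0=(1,r,t)$ with $C(t,r)\neq0$. For primes $p$, Lemma \ref{pet} gives $C(p^2t,pr)\ll p^{\kappa-1/2+\eps}$, and $\kappa\leq k-1$. Hence, as $p\to\infty$,
\[
|a(pv_0)|=|p^{k-1}C(t,r)+C(p^2t,pr)|\asymp p^{k-1}\asymp Q(pv_0)^{(k-1)/2}.
\]
This finishes the proof of Theorem \ref{thm1}.

\end{document}
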